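\documentclass[12pt]{iopart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\diam}{\mathrm{diam}\,}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\opensquare\par\vspace{5pt}}
\newcommand{\step}[1]{\par\vspace{5pt}\noindent{\em #1}}

\begin{document}

\title[The Jewett-Krieger theorem on the two-torus]{The Jewett-Krieger theorem
for $C^1$ diffeomorphisms of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an ergodic automorphism of a nonatomic Lebesgue space is
isomorphic to a minimal, uniquely ergodic $C^1$ diffeomorphism of the two-torus
if and only if its entropy is finite. If homeomorphisms of the two-torus are
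allowed, then no restriction on the entropy is needed. As an application we
obtain minimal, uniquely ergodic $C^1$ surface diffeomorphisms which are
Bernoulli with any prescribed finite positive entropy. This answers a question
of B\'eguin, Crovisier and Le Roux which goes back to Herman.
\end{abstract}

\section{Introduction}

\noindent
Much work has been devoted to the constraints that an ergodic measure with
positive entropy imposes on the surrounding topological dynamics. On a compact
metric space such a measure produces proper asymptotic pairs \cite{bhr}.
Arbieto and Morales \cite{am} showed that it is expansive (i.e. the dynamical
balls of some fixed radius are null) and that it vanishes on stable classes.
In the opposite direction, the theorem of Jewett \cite{j} and Krieger \cite{kr}
gives every ergodic system a {\em strictly ergodic} (i.e. minimal and uniquely
ergodic) model. So, no measurable property can force a periodic orbit, a proper
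subsystem or a second invariant measure. But these models live on Cantor sets,
and manifolds behave differently: by Katok \cite{k}, a $C^{1+\alpha}$ surface
diffeomorphism with positive entropy has horseshoes.

Herman asked whether a diffeomorphism with positive entropy can be minimal or
strictly ergodic (see \cite{k}, p. 141), and he found a minimal one in dimension
four \cite{h}. On the two-torus $\TT^2$ there are {\em homeomorphisms} with
positive entropy which are minimal (Rees \cite{r}) and even strictly ergodic
(B\'eguin, Crovisier and Le Roux \cite{bcl}). The latter authors asked if such
examples can be H\"older or $C^1$. In \cite{bcl2}, the work closest to ours,
they proved that the class of systems with a strictly ergodic model on a given
manifold of dimension at least two is closed under ergodic extensions. They
deduced that every ergodic system {\em with an irrational eigenvalue} is
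isomorphic to a strictly ergodic homeomorphism of $\TT^2$. Without unique
ergodicity, all ergodic systems of finite entropy are realized on $\TT^2$ by
Lind and Thouvenot \cite{lt}. Let us also mention the recent preprint
\cite{oa}, which exhibits a zero entropy system with no $C^\infty$ model
preserving a smooth volume.

Here we prove that {\em every nonatomic ergodic system with finite entropy is
isomorphic to a strictly ergodic $C^1$ diffeomorphism of $\TT^2$}
(Theorem \ref{thA}). The entropy must be finite by \cite{ku}, the class $C^1$
cannot be replaced by $C^{1+\alpha}$ by \cite{k}, and the dimension cannot be
lowered. The same construction shows that {\em every nonatomic ergodic system is
isomorphic to a strictly ergodic homeomorphism of $\TT^2$} (Theorem \ref{thB}),
which removes the spectral hypothesis in \cite{bcl2}. In particular, the
expansive measures found in \cite{am} can be the only invariant measure of a
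$C^1$ surface diffeomorphism, whatever their isomorphism class of finite
entropy.

Our map is a limit of conjugates of a translation, as in \cite{ak}, and the
conjugacies are defined floor by floor on towers, as in \cite{r} and
\cite{bcl}. We borrow from Newhouse \cite{n} (see also \cite{bcf}) the idea that
a $C^1$ small perturbation made after a long stretch creates a horseshoe with
many branches. Slow rotations exchanging the expanded and contracted directions
come from the Ma\~n\'e-Bochi argument \cite{b}, and alternating between the two
coordinates of a translation is a device of Yoccoz used in \cite{f}. A nested
$C^1$ construction of hyperbolic measures, with zero entropy, appears in
\cite{bcs}.

Three further ingredients are needed. First, a horseshoe created along a tower
has to be undone along the same tower, which would waste half of the time at
every level. We avoid this by interleaving two messages, one read while the
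horseshoe is iterated and the other while it is undone. Second, each floor
crosses all the floors of the previous tower. The relative phase of two
consecutive towers can then be dictated by the given system, and so no
eigenvalue is required. Third, the orbits escaping from a horseshoe fall into a
sink which also follows an admissible message. This leads to unique ergodicity.

\section{Definition of the towers and the moves}

\noindent
This section introduces the translation, its towers and the planar
diffeomorphisms from which the conjugacies will be assembled.

Let $A_0$ be a large power of $2$, define $A_k$ by
$\log_2A_{k+1}=(\log_2A_k)^2$ and put $P_k=A_{k-1}^2$. The letter $C$ and the
symbol $O(\cdot)$ refer to absolute constants. Since $A_0$ is large we can use
freely that
$$
A_k^C\leq A_{k+1}^{1/100}\quad\mbox{ and }\quad \log A_{k+2}\leq A_k .
$$
Rectangles have sides parallel to the axes, and time intervals consist of
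integers. The coordinates of $\TT^2=\mathbb{R}^2/\mathbb{Z}^2$ are
$\xi_0,\xi_1$, and the subscripts of $\xi_k$ and $\gamma_k$ are read modulo $2$.

\begin{lemma}
\label{rotation}
There are a translation $R(z)=z+(\gamma_0,\gamma_1)$ of $\TT^2$ and, for
$k\geq1$, numbers $\ell_k>0$ and integers $T_k\in[A_k^{0.9},A_k]$ and
$M_k\leq16A_k^{20}$ with the following properties.
\begin{itemize}
\item[(a)] If $I$ is a half-open arc of length $\ell_k$, the arcs $I+t\gamma_k$,
$0\leq t<T_k$, are disjoint and have total length at least $1-A_k^{-1/2}$. Every
point outside them enters $I$ after at most $4A_{k-1}^{10}$ rotations by
$\gamma_k$.
\item[(b)] Among $M_k$ consecutive points of any $R$-orbit, the proportion lying
in any given rectangle is its area plus $O(A_k^{-10})$.
\end{itemize}
\end{lemma}

\pf
Take distinct primes $d_k,d_k'\in[A_k^{10},4A_k^{10}]$. Choose successively
vectors $\gamma^{(k)}$ whose coordinates are reduced fractions with denominators
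$d_k$ and $d_k'$, with
$\gamma^{(k+1)}-\gamma^{(k)}\in[1/A_{k+1},2/A_{k+1}]^2$. Their limit
$\gamma=(\gamma_0,\gamma_1)$ satisfies
$\gamma-\gamma^{(k)}\in[1/A_{k+1},3/A_{k+1}]^2$. The multiples of $\gamma^{(k)}$
fill the $d_k\times d_k'$ grid, and $M_k=d_kd_k'$ consecutive points of an
$R$-orbit are within $A_k^{-10}$ of a translate of this grid. This gives (b),
and also the irrationality of $\gamma_0$ and $\gamma_1$.

By Legendre's criterion the corresponding coordinate of $\gamma^{(k-1)}$ is a
convergent of $\gamma_k$. Let $d\leq4A_{k-1}^{10}$ be its denominator and $T_k$
the next denominator. Then $A_k/(3d)-d<T_k<A_k/d$. Let $\ell_k=\|d\gamma_k\|$ be
the distance from $d\gamma_k$ to $\mathbb{Z}$. As is well known, the circle
splits into a tower of height $T_k$ over $I$ and a tower of height $d$ over an
arc of length $\|T_k\gamma_k\|<1/T_k$, whose top is mapped into $I$. This gives
(a).
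\epf

The {\em base} of level $k$ is the annulus $B_k=\{\xi_k\in I_k\}$, where $I_k$
is a half-open arc of length $\ell_k$ to be located later. The {\em floors} are
the sets $R^tB_k$, $0\leq t<T_k$. We identify $B_k$ with the unit square by
coordinates $(u,v)$, where $u$ is $\xi_k$ rescaled and $v=\xi_{k+1}$. Writing
$P=P_k$ and $V=[1/P,1-1/P]$ we define in $B_k$:
\begin{itemize}
\item the {\em core} $Q_k=V\times V$;
\item the {\em ports} $\pi_i([-1,1])\times V$, $2\leq i\leq P-2$, where
$\pi_i(x)=i/P+x/P^2$; a port is {\em even} or {\em odd} according to $i$;
\item the {\em bulk}, which is the union of the rectangles
$[i/P+2/P^2,(i+1)/P-2/P^2]\times V$, $2\leq i\leq P-3$.
\end{itemize}
The bulk fills all but a proportion $O(1/P_k)$ of $B_k$.

The annulus $B_{k+1}$ is perpendicular to $B_k$. We cut it into
$N_k=\lfloor P_k/(60\ell_k)\rfloor\leq A_k^2$ congruent rectangles, the {\em
cells}, by dividing the range of $\xi_k$. Each cell is identified with
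$[-6,6]^2$ by {\em cell coordinates} $(x,y)$, which are increasing affine
functions of $\xi_k$ and $\xi_{k+1}$ respectively. A translate of a cell lying
in $Q_k$ has $u$-width in $[60/P_k,61/P_k]$. The quotient of its $v$-height by
its $u$-width is
$$
\omega_k=N_k\ell_k\ell_{k+1}\in[\ell_{k+1},1].
$$

\begin{defi}
A map has {\em ratio} $\varrho$ on a rectangle if it is affine there and its
linear part is $\diag(\varrho,1)$ followed by a similarity. Unless cell
coordinates are mentioned, the rectangle carries the coordinates $(u,v)$.
\end{defi}

Thus, if $\Psi$ has ratio $\varrho\,\omega_k$ on a rectangle of $Q_k$ and $R^s$
sends a cell into $Q_k$, then $\Psi R^s$ has ratio $\varrho$ in cell coordinates
on the corresponding part of the cell.

Let $Z\subset B_{k+1}$ be a union of at most four consecutive cells. A {\em
visit} of $Z$ is a time $s$ with $R^sZ\subset Q_k$, and its {\em pass} is the
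interval $[s,s+T_k)$. A time $s$ is a visit when a corner of $R^sZ$ lies in a
certain rectangle of area $\ell_k(1-O(1/P_k))$. Hence Lemma \ref{rotation}
implies the following.

\begin{lemma}
\label{visits}
The passes of $Z$ are disjoint. In any time interval of length at least
$A_k^{22}$, the passes contained in it cover all but a proportion $O(1/P_k)$.
\end{lemma}

Now we turn to the moves.

\begin{defi}
A diffeomorphism $g$ of a square has {\em cost} at most $c$ if it is the
time-one map of smooth vector fields $Z_t$, piecewise smooth in $t$ and
supported in a compact subset of the interior, with
$\int_0^1\sup\|DZ_t\|\,dt\leq c$.
\end{defi}

The cost is subadditive and invariant under inversion. For every integer
$E\geq1$, cutting the isotopy writes $g$ as a product of $E$ {\em steps}. The
derivatives of the steps and of their inverses are within $e^{c/E}-1$ of the
identity.

\begin{lemma}
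\label{rectangles}
Let $0<\epsilon\leq\delta\leq1/2$. Let $(Z_i)$ and $(Z_i')$ be two families of
closed rectangles in the unit square, with sides at least $\epsilon$. Suppose
that the members of each family are at distance at least $\delta$ from each
other and from the boundary. Then any orientation preserving affine bijections
$Z_i\to Z_i'$ extend to a diffeomorphism of cost
$O(\delta^{-3}\log(1/\epsilon))$.
\end{lemma}

\pf
A diagonal linear field, cut off in the $\delta/3$-neighborhood of $Z_i$,
shrinks $Z_i$ affinely to the concentric square of side $\epsilon/1000$. Doing
this for both families costs $O(\delta^{-1}\log(1/\epsilon))$. It remains to
carry $O(\delta^{-2})$ small squares onto others by rigid motions.

If an initial center is within $\delta/10$ of a final center, translate its
square by $\delta/4$ directly away from that center. Now all the initial and
final centers are $\delta/10$-separated. Move the squares one at a time along
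segments, with detours along the circles of radius $\delta/30$ about the other
centers. Each path has bounded length. Constant fields cut off at distance
$\delta/60$ from the moving center perform each motion with cost
$O(\delta^{-1})$. A final rotation of each square costs $O(1)$.
\epf

The last move is a horseshoe with a sink, defined in $[-6,6]^2$. Let $D_r$ be
the closed disc of radius $r$ about the origin, $K=[-1,1]^2$ and
$\Delta=[1/4,3/4]$. Fix $0<\kappa\leq1/8$. Using cut off linear fields we choose
diffeomorphisms
\begin{itemize}
\item $\rho$, of cost $O(1)$ as a diffeomorphism of $K$, equal to
$(x,y)\mapsto(-y,x)$ on $D_{0.9}$;
\item $G_0$, of cost $O(1)$, which moves points radially inwards, is the
identity on $D_2$ and outside $D_5$, and sends $D_4$ into $D_3$;
\item $G_1$, of cost $O(\log(1/\kappa))$, supported in $D_4$ and equal to
$(x,y)\mapsto(y,-\kappa x)$ on $D_3$.
\end{itemize}
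Put $G=G_1G_0$. Given an interval $J$, let $\phi_J:[-1,1]\to J$ be the
increasing affine bijection. Let $\mathcal{J}$ be a family of disjoint closed
intervals of length $2\lambda$ in $\Delta$. For $J,J'\in\mathcal{J}$ let
$\rho_{JJ'}$ be the conjugate of $\rho$ by
$(x,y)\mapsto(\phi_J\phi_{J'}(x),y)$. These maps are supported in the disjoint
strips $\phi_J(J')\times[-1,1]$, and we define
$$
F=G\circ\prod_{J,J'}\rho_{JJ'}.
$$

\begin{lemma}
\label{horseshoe}
\begin{itemize}
\item[(a)] If $x\in\Delta$ and $|y|\leq1/8$, then
$F(\phi_J\phi_{J'}(x),y)=(x,-\kappa\,\phi_J\phi_{J'}(-y))$. This affine map has
linear part $\diag(\lambda^{-2},\kappa\lambda^2)$.
\item[(b)] Let $z_j=F^j(z_0)$ and let $j_0\leq\infty$ be the first $j\geq0$ with
$z_j\in D_4$. The points $z_j$, $j<j_0$, move monotonically along a ray. For all
but $O(\log(1/\lambda))$ indices $j\geq j_0$, the point $z_j$ lies in
$[-\lambda,\lambda]\times[-1,1]$ or in $J\times[-1,1]$ for some
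$J\in\mathcal{J}$.
\end{itemize}
\end{lemma}

\pf
Item (a) is a direct computation. If $z_j,z_{j+1}\notin D_4$ then
$z_{j+1}=G_0(z_j)$, which proves the first part of (b). Let
$\Lambda(x,y)=(y,-\kappa x)$, so that $\Lambda^2=-\kappa\,\id$. On
$D_4\setminus K$ we have $F(z)=t\Lambda z$ with $0<t=t(z)\leq1$. Hence an orbit
in $D_4$ reaches $K$ in at most two iterates. Afterwards it stays in
$[-1,1]\times[-1/8,1/8]$. If it is then outside all the strips at some moment,
its next point belongs to $[-1/8,1/8]^2$. On this invariant square $F=\Lambda$,
so the orbit converges exponentially to the origin.
\epf

\section{Definition of the conjugacies}
\label{sec-construction}

\noindent
Fix an infinite strictly ergodic subshift $(X,\sigma)$ over a finite alphabet,
with invariant probability $\mu$. We take $A_0$ large with respect to the size
of the alphabet, and $\kappa=1/8$. We shall define smooth diffeomorphisms $h_k$
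of $\TT^2$ which preserve each floor of level $k$, and are the identity on the
first floor, on the last floor and outside the floors. We put
$$
H_k=h_1\circ\cdots\circ h_k,\qquad f_k=H_kRH_k^{-1}.
$$

For each $k$ choose a nonempty clopen set $U_k\subset X$ whose return times
exceed $T_{k+1}^2$. Define the {\em clock} $\theta_k:X\to\mathbb{R}/\mathbb{Z}$
by $\theta_k(w)=i\gamma_k$, where $i\geq0$ is the least integer with
$\sigma^{-i}w\in U_k$. By minimality $\theta_k$ is well defined and locally
constant, and
\begin{equation}
\label{clock}
\theta_k(\sigma w)=\theta_k(w)+\gamma_k\quad\mbox{ whenever }\sigma w\notin U_k.
\end{equation}

Let $L_k=\lfloor T_k^{1/2}\rfloor$ and $E_k=\lceil T_k^{1/3}\rceil$. The first
$4L_k$ times of $[0,T_k)$ form the {\em prologue} and the last $4L_k$ form the
{\em epilogue}. The third quarter of the prologue and the second quarter of the
epilogue are the two {\em waits}. The remaining interval
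$S_k=[4L_k,T_k-4L_k)$ is divided into a {\em forward period}, a {\em pause} of
length $L_k$ and a {\em backward period}, in this order. The lengths of the two
periods differ by at most one.

Together with $H_k$ we construct the following data:
\begin{itemize}
\item a locally constant map $\nu_k$ from $X$ onto a finite set $\mathcal{A}_k$
of {\em names}, such that $\nu_k(w)$ determines the symbols
$w_0,\dots,w_{T_k-1}$;
\item disjoint closed intervals $W_{ab}\subset\Delta$, for
$a,b\in\mathcal{A}_k$, and a translate $W_0$ of one of them which is centered at
$0$ and disjoint from $\Delta$;
\item a number $\lambda_k>0$.
\end{itemize}
The {\em label} of $W_{ab}$ is $(a,b)$, and $W_0$ has the label of the interval
it copies. A {\em column} of level $k$ is a rectangle
$\pi_i(W)\times V\subset B_k$, where $W$ is one of these intervals. If $W$ has
label $(a,b)$, {\em the name of the column is $a$ in an even port and $b$ in an
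odd port}. We require three conditions.
\begin{itemize}
\item[(H1)] Each wait contains $E_k$ chosen times $t$, the {\em idle times}, for
which $H_kR^t$ has ratio $\omega_k$ on $Q_k$.
\item[(H2)] For each column $\Gamma$ the pause contains $E_k$ chosen times $t$,
the {\em stretch times} of $\Gamma$, for which $H_kR^t$ has ratio
$\omega_k\lambda_k^{-2}$ on $\Gamma$.
\item[(H3)] We have $\log(1/\lambda_k)\leq T_k^2$, and each $W_{ab}$ contains at
least $2^{T_k/(3A_{k-1})}$ chosen disjoint closed intervals of length
$2\lambda_k$, called {\em letters}.
\end{itemize}
We denote by $\Omega_k$ the union of the sets $H_kR^tQ_k$ with $t$ idle and the
sets $H_kR^t\Gamma$ with $t$ a stretch time of $\Gamma$.

For $k=1$ let $\nu_1(w)=w_0\cdots w_{T_1-1}$. Since $T_1$ is large we can choose
the intervals and $\lambda_1$ satisfying (H3). On each floor belonging to a wait
or to the pause, let $h_1$ shrink the core affinely onto a rectangle of the
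shape required by (H1) or (H2). No smallness is demanded of $h_1$.

Suppose that level $k$ has been built and let $I_{k+1}$ be located arbitrarily.
We define level $k+1$ in five steps, writing $T=T_k$, $T'=T_{k+1}$ and
$\lambda=\lambda_k$. In every cell of $B_{k+1}$ we consider the map $F$ of Lemma
\ref{horseshoe} associated to the family $\mathcal{J}$ of all letters of level
$k$. We also fix a letter $J_*$.

\step{Step 1: the names.}
By Lemma \ref{visits} there is an integer $n$ with
$$
(1-O(1/P_k))T'\leq2nT\leq T'
$$
such that every cell $c$ has visits $s_0<\cdots<s_{n-1}$ with passes inside the
forward period of level $k+1$, and visits $s'_{n-1}<\cdots<s'_0$ with passes
inside the backward period. Fix these visits for each cell. Those with index
$j\geq1$ are the {\em working visits} of $c$.

Given $w\in X$ let $c(w)$ be the cell whose (half-open) range of $\xi_k$
contains $\theta_k(w)$. Using the visits of this cell we define
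$$
\nu_{k+1}(w)=(c(w),J_1,\dots,J_{n-1}),
$$
where $J_j$ is a letter in the interval $W_{ab}$ with
$a=\nu_k(\sigma^{s_j}w)$ and $b=\nu_k(\sigma^{s_j'}w)$. However the letters are
selected, they determine the symbols of $w$ in the working passes. There remain
$O(T'/A_{k-1}^2)$ positions in $[0,T')$. By (H3) the selection of the letters
can store
$$
(n-1)\frac{T}{3A_{k-1}}\geq\frac{T'}{9A_{k-1}}
$$
bits, and we use it to encode the symbols at those positions by a fixed
injective rule for each cell. Then $\nu_{k+1}$ is locally constant and
determines $w_0,\dots,w_{T'-1}$. By convention $J_0=J_*$ for every name.

\step{Step 2: the intervals.}
Let $\zeta=A_k^{-10}$. For each ordered pair of cells choose an affine map
$\psi_{cc'}:[-1,1]\to\Delta$ of slope $\zeta$, so that the images are
$\zeta$-separated. For names $a=(c,J_1,\dots,J_{n-1})$ and
$b=(c',J_1',\dots,J_{n-1}')$ of level $k+1$ we interleave the letters:
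\begin{equation}
\label{interleave}
W_{ab}=\psi_{cc'}\,\phi_{J_0}\,\phi_{J_1'}\phi_{J_1}\,\phi_{J_2'}\phi_{J_2}\cdots
\phi_{J_{n-1}'}\phi_{J_{n-1}}\,\phi_{J_*}(\Delta).
\end{equation}
These intervals are disjoint and have length $\zeta\lambda^{2n}/2$. Choose one
of them, and let $\psi_0$ be the translate of its map $\psi_{cc'}$ for which the
same formula gives an interval $W_0$ centered at $0$. We attach the same pair
$(c,c')$ to $\psi_0$.

\step{Step 3: two diffeomorphisms of the square $B_{k+1}$.}
In the following formulas the source has coordinates $(u,v)$, the target has
cell coordinates, and the signs are chosen to preserve the orientation of the
torus. The first diffeomorphism, $q$, sends $Q_{k+1}$ into a fixed cell by
$(u,v)\mapsto(\omega_{k+1}u,\pm v)$.

The second one, $r$, is prescribed on each rectangle
$\pi_i\psi([-1,1])\times V$ of $B_{k+1}$, where $\psi$ is one of the maps in
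Step 2. If $(c,c')$ is the pair attached to $\psi$, we put
$$
r(\pi_i\psi(x),v)=\left\{
\begin{array}{ll}
(x,\;y_0\pm\zeta v) & \mbox{in the cell $c$, for $i$ even},\\
(\phi_{J_*}(x),\;y_0\pm\lambda\zeta v) & \mbox{in the cell $c'$, for $i$ odd}.
\end{array}\right.
$$
In both cases the ratio is $\varrho=P_{k+1}^2\zeta^{-2}$. In addition, $r$ sends
each rectangle of the bulk affinely onto a rectangle
$[-1,1]\times[y_0,y_0+\zeta]$ of some cell. There are $O(A_k^6)$ rectangles in
all. So, we can choose the heights $y_0$ in such a way that the images are
$\zeta$-separated and lie in $[-1,1]\times[-1/8,1/8]$. Lemma \ref{rectangles}
applies with $\delta=A_k^{-15}$ and $\log(1/\epsilon)=O(A_k^2)$, by (H3) and the
bound $\log(1/\omega_{k+1})=O(A_k)$. It provides $q$ and $r$ with cost at most
$A_k^C$.

Let $\Gamma$ be a column of level $k+1$ with name $(c,J_1,\dots,J_{n-1})$. Then
$r(\Gamma)$ lies in the cell $c$, and we claim that
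\begin{equation}
\label{reading}
F^jr(\Gamma)\subset J_j\times[-1/8,1/8],\qquad 0\leq j<n.
\end{equation}
Indeed, by Lemma \ref{horseshoe}(a) each iterate of $F$ erases two letters from
(\ref{interleave}). In an even port the successive pairs are
$(J_0,J_1'),(J_1,J_2'),\dots,(J_{n-1},J_*)$, and they begin with the letters of
$a$. In an odd port $r$ has inserted an extra letter. The pairs are then
$(J_*,J_0),(J_1',J_1),\dots,(J_{n-1}',J_{n-1})$, and they begin with the letters
of $b$. This proves (\ref{reading}). It also shows that, for $0\leq j\leq n$,
the map $F^j$ is affine on $r(\Gamma)$ with linear part
$\diag(\lambda^{-2j},\kappa^j\lambda^{2j})$ and image in $K$. We define
$\lambda_{k+1}$ by
\begin{equation}
\label{lambda}
\omega_{k+1}\lambda_{k+1}^{-2}=\varrho\,\kappa^{-n}\lambda^{-4n},
\end{equation}
so that $F^nr$ has ratio $\omega_{k+1}\lambda_{k+1}^{-2}$ on every column.

\step{Step 4: the schedule.}
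We shall define diffeomorphisms $e_t$, $0\leq t<T'$, compactly supported in the
interior of the square $B_{k+1}$, and put
$$
g_t=e_t\circ\cdots\circ e_0,\qquad
h_{k+1}=R^tg_tR^{-t}\ \mbox{ on }R^tB_{k+1}.
$$
To {\em perform} a map means to write it as a product and to use the factors, in
order, as the $e_t$ at specified times. Factors with disjoint supports may share
a time. Wherever nothing is specified, $e_t$ is the identity.

First we show that any diffeomorphism of cost at most $A_k^C$ can be performed
within any $L_{k+1}$ consecutive times. Split it into $A_k^C$ steps $\id+\eta$
with $\|\eta\|_{C^1}\leq A_k^{-10}$. Take smooth functions
$0=\chi_0\leq\chi_1\leq\cdots\leq\chi_{N_k}=1$ of $v$, with derivatives
$O(N_k)$, such that each $\chi_i-\chi_{i-1}$ is supported in two adjacent cells.
Then $\id+\eta$ is the product of the maps
$$
(\id+\chi_i\eta)\circ(\id+\chi_{i-1}\eta)^{-1}.
$$
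Each of them is supported in a union $Z$ of at most four consecutive cells. In
cell coordinates its derivative is within $O(A_k^{-6})$ of the identity. We use
it at a time $s+\tau$, where $s$ is the next available visit of $Z$ and $\tau$
is idle at level $k$. By Lemma \ref{visits} the whole process takes at most
$A_k^C<L_{k+1}$ units of time.

In this way we perform $q$ in the second quarter of the prologue and $rq^{-1}$
in its fourth quarter. We perform $qr^{-1}$ in the first quarter of the epilogue
and $q^{-1}$ in its third quarter.

During the two periods each cell $c$ is treated separately. Let $s$ be one of
its visits $s_j$ or $s_j'$. The image under $R^s$ of the square $K\subset c$ has
$u$-width at least $10/P_k$, so it crosses ports of both parities. Choose such a
port $\pi_i$, {\em even if $s=s_j$ and odd if $s=s_j'$}. By Lemma
\ref{rectangles} there is a diffeomorphism $\alpha_s$ of $[-2,2]^2$, of cost
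$O(\log P_k)$, which is a homothety on $K$ and such that $R^s\alpha_s(x,y)$ has
$u$-coordinate $\pi_i(x)$ for $(x,y)\in K$. In the pass of $s=s_j$ we perform,
in $E_k$ steps each:
\begin{itemize}
\item $\alpha_s$, at the times $s+\tau$ with $\tau$ idle in the prologue of
level $k$;
\item every $\alpha_s\rho_{JJ'}\alpha_s^{-1}$, at the times $s+\tau$ with $\tau$
a stretch time of the column of level $k$ which contains
$R^s\alpha_s(J\times[-1,1])$;
\item $G\alpha_s^{-1}$, at the times $s+\tau$ with $\tau$ idle in the epilogue
of level $k$.
\end{itemize}
The steps of $\alpha_s\rho_{JJ'}\alpha_s^{-1}$ are the conjugates of the steps
of $\rho$. The net effect of this pass on $c$ is $F$. In the pass of $s=s_j'$ we
perform in the same manner $\alpha_sG^{-1}$, then the maps
$\alpha_s\rho_{JJ'}^{-1}\alpha_s^{-1}$, and then $\alpha_s^{-1}$. The net effect
is $F^{-1}$.

Consequently $g_t=q$ in the waits, $g_t=F^nr$ in the pause, and $g_t=\id$ in the
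first $L_{k+1}$ and the last $L_{k+1}$ times.

\step{Step 5: the conditions (H1)--(H3).}
If $s$ is a visit of a cell and $\tau$ is idle at level $k$, then $H_kR^{s+\tau}$
is a similarity on that cell, in cell coordinates. Moreover,
$H_{k+1}R^t=H_kR^tg_t$ on $B_{k+1}$. By Lemma \ref{visits} each cell has at
least $E_{k+1}$ passes inside each wait and inside the pause. We choose the idle
times of level $k+1$ among the times $s+\tau$ given by these passes for the cell
containing $q(Q_{k+1})$. We choose the stretch times of a column $\Gamma$
likewise, for the cell containing $r(\Gamma)$. Then (H1) follows from the
definition of $q$ and (H2) from (\ref{lambda}). This choice also gives
\begin{equation}
\label{omega}
\Omega_{k+1}\subset\Omega_k .
\end{equation}
By (\ref{lambda}) we have $\log(1/\lambda_{k+1})\leq T'A_k^C\leq T'^2$ and
$\lambda_{k+1}\leq\kappa^{n/2}\lambda^{2n}$. The intervals (\ref{interleave})
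have length $\zeta\lambda^{2n}/2$, so each contains at least $\kappa^{-n/3}=2^n$
disjoint intervals of length $2\lambda_{k+1}$. As $n\geq T'/(3A_k)$ we obtain
(H3). This completes the induction.

\vspace{5pt}

We still have to locate the arcs $I_k$. Enumerate a countable basis of nonempty
open sets of $\TT^2$ and treat them one after another. If $O$ is the next one
and level $k$ has been built, take $p\in H_k^{-1}(O)$. Choose $m>k$ so large
that the square $Z$ of side $A_m^{-2}$ centered at $p$ lies in $H_k^{-1}(O)$.
For $k<j\leq m$ center $I_j$ at $\xi_j(p)$. Then $Z\subset B_j$, so $h_j$ is the
identity on $Z$. Therefore,
\begin{equation}
\label{dense}
H_m(Z)\subset O\quad\mbox{ for a square $Z$ of side }A_m^{-2}.
\end{equation}

\section{Some properties of the limit map}
\label{sec-properties}

\noindent
We now pass to the limit and describe all the orbits of the resulting map.

\begin{prop}
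\label{convergence}
The maps $f_k$ converge in the $C^1$ topology to a $C^1$ diffeomorphism $f$.
Moreover, $\Phi_k=f_{k+1}f_k^{-1}$ is supported in $\Omega_k$.
\end{prop}

\pf
As $g_0=g_{T_{k+1}-1}=\id$, the commutator $h_{k+1}Rh_{k+1}^{-1}R^{-1}$ equals
$R^te_tR^{-t}$ on $R^tB_{k+1}$ and is the identity outside these floors. Thus
$\Phi_k$ is the product of the maps $(H_kR^t)e_t(H_kR^t)^{-1}$, which have
disjoint supports. These supports lie in $\Omega_k$ by Step 4.

Consider a factor used at $t=s+\tau$ with $\tau$ idle. In cell coordinates its
derivative is within $O(T_k^{-1/3}\log P_k)$ of the identity, and $H_kR^t$ is a
similarity on the cells containing its support. So the same estimate holds after
conjugation.

Any other factor is a step of $\rho^{\pm1}$ conjugated by the map
$(x,y)\mapsto\alpha_s(\phi_J\phi_{J'}(x),y)$. This map has ratio $\lambda_k^2$
on $K$ and, by (H2), $H_kR^t$ has ratio $\lambda_k^{-2}$ in cell coordinates on
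its image. Their composition is a similarity. Hence the conjugated factor has
derivative within $O(T_k^{-1/3})$ of the identity.

We conclude that $\|D\Phi_k-\id\|\leq T_k^{-1/4}$. Since $\Phi_k$ is isotopic to
the identity and has fixed points, it also moves points by at most $T_k^{-1/4}$.
These bounds are summable, so $f_k$ converges in the $C^1$ topology and the
Jacobians stay away from zero. The limit is a local diffeomorphism homotopic to
the identity, and so a diffeomorphism.
\epf

In the rest of this section we only use that $f_k\to f$ uniformly, that $\Phi_k$
is supported in $\Omega_k$, and that $\Phi_k$ and $f_{k+1}^{\pm1}$ have
Lipschitz constants at most $\exp(A_k^3)$ for $k$ large.

By (\ref{omega}) every $\Phi_j$, $j\geq k$, is supported in $\Omega_k$. So it
preserves each of the disjoint discs $H_kR^tQ_k$, with $t$ in a wait or in the
pause, and it is the identity outside them. It follows that $H_k^{-1}fH_k$ is
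$R$ followed by a map which preserves the floors of level $k$ and only moves
points in the floors of the waits and the pause.

\begin{defi}
A {\em $k$-ascent} of the orbit of $p$ is a time interval $[s,s+T_k)$ with
$f^s(p)\in H_kB_k$.
\end{defi}

The previous observation and Lemma \ref{rotation}(a) give two facts. The
$k$-ascents of any orbit are disjoint and separated by gaps of length at most
$4A_{k-1}^{10}$. Moreover, in the forward period of an ascent,
\begin{equation}
\label{exact}
f^{s+t}(p)=H_kR^t(z)\quad\mbox{ for a fixed }z\in B_k .
\end{equation}
The same holds, possibly with other points $z$, in the backward period and for
$0\leq t<L_k$.

\begin{prop}
\label{minimal}
The map $f$ is minimal.
\end{prop}

\pf
Take $O$, $m$ and $Z$ as in (\ref{dense}). Every orbit has an $(m+1)$-ascent,
and $h_{m+1}$ is the identity on the first $L_{m+1}$ floors. So by (\ref{exact})
the orbit contains points $H_mR^t(z)$, $0\leq t<L_{m+1}$. Since $L_{m+1}>M_m$,
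Lemma \ref{rotation}(b) gives one such $t$ with $R^t(z)\in Z$. Hence the orbit
meets $O$.
\epf

The next lemma links consecutive levels.

\begin{lemma}
\label{position}
Let $z\in B_{k+1}$, let $c$ be the cell containing $r(z)$ and put $z_j=F^jr(z)$.
Let $s$ be the visit $s_j$ or $s_j'$ of $c$. For $0\leq\tau<T_k$ we have
$H_{k+1}R^{s+\tau}(z)=H_kR^\tau(z')$ with $z'=R^sg_{s+\tau}(z)\in Q_k$. If
$\tau\in S_k$, then:
\begin{itemize}
\item[(a)] $z'=R^s(z_j)$ whenever $z_j\notin D_4$;
\item[(b)] $z'$ lies in the column over $W$, in the port chosen for $s$,
whenever $z_j\in W\times[-1,1]$ and $W$ is one of the labelled intervals of
level $k$.
\end{itemize}
\end{lemma}

\pf
The first assertion holds because the maps performed in the two periods preserve
the cells. The point $z$ is at $z_j$ just before the pass of $s_j$ and just
after the pass of $s_j'$. Thus, for $\tau\in S_k$, we have
$g_{s+\tau}(z)=\alpha_s(\tilde z)$, where $\tilde z$ is obtained from $z_j$ by
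steps of the maps $\rho_{JJ'}^{\pm1}$. These steps preserve $W\times[-1,1]$.
Like $\alpha_s$, they are supported in $D_4$. Both items follow.
\epf

For $a\in\mathcal{A}_k$ and $0\leq t<T_k$ we define
$$
Y_k(a,t)=\bigcup\{H_kR^t\Gamma:\ \Gamma\mbox{ is a column of level $k$ with name }a\}.
$$
For each $k$ these compact sets are nonempty and pairwise disjoint. We say that
a $k$-ascent $[s,s+T_k)$ of the orbit of $p$ is {\em named} (with name $a$) if
$f^{s+t}(p)\in Y_k(a,t)$ for all $t\in S_k$.

\begin{prop}
\label{named}
Along every orbit of $f$, the times outside the named $k$-ascents have upper
density $O(1/P_k)$.
\end{prop}

\pf
Call a $k$-ascent {\em regular} if, for every $t\in S_k$, the point $f^{s+t}(p)$
is the image under $H_kR^t$ of a point in the bulk or in a column. Named ascents
are regular.

Consider one of the two periods of a $(k+1)$-ascent and the point $z$ which
(\ref{exact}) associates to it. Let $z_j$ be as in Lemma \ref{position} and
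$j_0$ as in Lemma \ref{horseshoe}(b). The $n$ chosen passes of the cell of
$r(z)$ are $k$-ascents, and they cover all but a proportion $O(1/P_k)$ of the
period. Since $[-\lambda_k,\lambda_k]\subset W_0$, Lemmas \ref{horseshoe}(b) and
\ref{position}(b) show that those with $j\geq j_0$ are named, with $O(T_k^2)$
exceptions. These exceptions occupy a proportion $O(1/P_k)$ of the period.

If the $(k+1)$-ascent is regular, then $r(z)\in K$ and $j_0=0$. This proves:
\begin{itemize}
\item[(i)] a regular $(k+1)$-ascent is covered by named $k$-ascents, except for
a proportion $O(1/P_k)$.
\end{itemize}

In general, the points $z_j$ with $j<j_0$ move monotonically along a segment of
length less than $1$ in $\TT^2$. Cut the period into windows of length $M_k$. In
all but $A_k^{10}$ windows, the points $z_j$ with $j<j_0$ whose visits $s$ fall
in the window stay within $A_k^{-10}$ of a single point $z_*$. By Lemma
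\ref{position}(a), such a pass can be irregular only if $R^s(z_*)$ is within
$A_k^{-10}$ of the complement of the bulk in $B_k$. This neighborhood is covered
by $O(P_k)$ rectangles of total area $O(\ell_k/P_k)$. By Lemma
\ref{rotation}(b) there are $O(M_k\ell_k/P_k)$ such visits in the window, and
each accounts for $T_k\leq1/\ell_k$ units of time. This proves:
\begin{itemize}
\item[(ii)] every $(k+1)$-ascent is covered by regular $k$-ascents, except for a
proportion $O(1/P_k)$.
\end{itemize}
The $(k+2)$-ascents cover all but a proportion $O(1/P_{k+2})$ of any orbit. We
finish by applying (ii) to them and then (i).
\epf

Now we compare the named ascents with the orbits of $X$. Let $t_k(w)$ be the
integer $t\in[0,T_k)$ with $\theta_k(w)\in I_k+t\gamma_k$, or $0$ if there is
none. Define
$$
Y_k(w)=Y_k\left(\nu_k(\sigma^{-t_k(w)}w),\,t_k(w)\right).
$$
This set depends on $w$ in a locally constant way.

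\begin{lemma}
\label{nested}
Let $w\in X$, let $s$ be a working visit of the cell $c(w)$ in $B_{k+1}$ and let
$\tau\in S_k$. Then,
$$
Y_{k+1}(\nu_{k+1}(w),s+\tau)\subset H_kR^\tau\Gamma\subset Y_k(\nu_k(\sigma^sw),\tau)
$$
for a single column $\Gamma$ of level $k$. If $\sigma^iw\notin U_k$ for
$0\leq i<T_{k+1}$, the last set is $Y_k(\sigma^{s+\tau}w)$. The times $s+\tau$
fill all but a proportion $O(1/P_k)$ of $[0,T_{k+1})$.
\end{lemma}

\pf
Let $s$ be $s_j$ or $s_j'$. By (\ref{reading}), $F^jr$ sends all the columns
named $\nu_{k+1}(w)$ into $J_j\times[-1,1]$. By Step 1 the letter $J_j$ lies in
the interval labelled $(\nu_k(\sigma^{s_j}w),\nu_k(\sigma^{s_j'}w))$. The port
is even for $s_j$ and odd for $s_j'$, so Lemma \ref{position}(b) gives the
inclusions. Since $s$ is a visit of $c(w)$ we have
$\theta_k(w)+s\gamma_k\in I_k$. If the orbit avoids $U_k$, then (\ref{clock})
yields $t_k(\sigma^{s+\tau}w)=\tau$, which is the second assertion. The last one
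follows from the choice of $n$.
\epf

\begin{lemma}
\label{diameter}
For $k$ large and every $a\in\mathcal{A}_{k+2}$ we have
$\diam Y_{k+2}(a,t)\leq1/A_k$ for all but a proportion $O(1/P_k)$ of the times
$t\in[0,T_{k+2})$.
\end{lemma}

\pf
By Lemma \ref{nested} it is enough to prove the analogous assertion for the sets
$H_{k+1}R^t\Gamma$, $0\leq t<T_{k+1}$, where $\Gamma$ is a single column of
level $k+1$. By Step 3 the rectangle $F^jr(\Gamma)$ has width at most
$2\lambda_k^{2(n-j)}$ and height at most $\lambda_k^{2j}$ in cell coordinates.
So, if $\sqrt n\leq j\leq n-\sqrt n-1$, both $F^jr(\Gamma)$ and
$F^{j+1}r(\Gamma)$ have diameter at most $2^{-\sqrt n}$.

Consider the pass of $s_j$ or $s_j'$, and let $t_0=s+\tau$ correspond to the
first idle time $\tau$. Then $g_{t_0-1}(\Gamma)$ is one of these two rectangles.
On the cell, $H_kR^{t_0}$ is an injective similarity into a torus of area one,
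so it contracts. We obtain $H_{k+1}R^t\Gamma$, for any $t$ in the pass, by
applying $\Phi_k$ and then $f_{k+1}^{t-t_0}$ to $H_kR^{t_0}g_{t_0-1}(\Gamma)$.
As $\sqrt n\geq A_k^5$, its diameter is at most
$\exp(A_k^3T_k)\,2^{-\sqrt n}\leq1/A_k$. The passes considered fill all but a
proportion $O(1/P_k)$ of $[0,T_{k+1})$.
\epf

\begin{prop}
\label{isomorphism}
For $\mu$-a.e. $w$ the sets $Y_k(w)$ eventually decrease to a point $\Theta(w)$.
The map $\Theta$ is an isomorphism from $(X,\sigma,\mu)$ to
$(\TT^2,f,\Theta_*\mu)$.
\end{prop}

\pf
By (\ref{clock}) and Lemma \ref{rotation}(a), all but a proportion $O(1/P_k)$ of
any orbit in $X$ is covered by {\em $k$-blocks}, i.e., by intervals
$[s,s+T_k)$ on which $t_k(\sigma^{s+t}w)=t$. In such a block
$Y_k(\sigma^{s+t}w)=Y_k(\nu_k(\sigma^sw),t)$. The $(k+1)$-blocks containing a
visit to $U_k$ have upper density at most $1/T_{k+1}$. Therefore, by Lemmas
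\ref{nested} and \ref{diameter} and the ergodic theorem, the relations
$$
Y_k(\sigma w)=f_kY_k(w),\qquad Y_{k+1}(w)\subset Y_k(w),\qquad
\diam Y_{k+2}(w)\leq1/A_k
$$
hold outside a set of measure $O(1/P_k)$. By the Borel-Cantelli lemma they hold
for all large $k$ on an invariant Borel set $X_0$ of full measure. Hence
$\Theta$ is defined and Borel on $X_0$, and $\Theta\sigma=f\Theta$.

If $w,w'\in X_0$ and $\Theta(w)=\Theta(w')$, then $Y_k(w)$ meets $Y_k(w')$ for
large $k$. So $t_k(w)=t_k(w')=t$ and
$\nu_k(\sigma^{-t}w)=\nu_k(\sigma^{-t}w')$, which implies $w_0=w_0'$. Applying
this to all the shifts we get $w=w'$. Thus $\Theta$ is injective on $X_0$, and
so it is an isomorphism.
\epf

\begin{prop}
\label{unique}
The only invariant probability of $f$ is $\Theta_*\mu$.
\end{prop}

\pf
Fix $k$, let $m\geq k+2$ and take $w\in X$. We claim that
\begin{equation}
\label{descent}
Y_m(\nu_m(w),t)\subset Y_k(\sigma^tw)
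\end{equation}
for all but a proportion $O(1/P_k)$ of the times $t\in[0,T_m)$. To see this,
apply Lemma \ref{nested} repeatedly from level $m$ down to level $k+1$. We get
disjoint intervals $[s,s+T_{k+1})$, which miss a proportion
$\sum_{j>k}O(1/P_j)$ of $[0,T_m)$, such that
$$
Y_m(\nu_m(w),s+t)\subset Y_{k+1}(\nu_{k+1}(\sigma^sw),t),\qquad t\in S_{k+1}.
$$
At most $T_m/T_{k+1}^2+1$ of these intervals contain a visit of the orbit of $w$
to $U_k$. In the others we apply Lemma \ref{nested} once more. This proves the
claim.

Now let $\varphi$ be continuous on $\TT^2$ with $|\varphi|\leq1$, and let
$\varphi_k(w)$ be its maximum on $Y_k(w)$. By (\ref{descent}), the average of
$\varphi$ along an $m$-ascent with name $\nu_m(w)$ is at most
$$
\frac{1}{T_m}\sum_{t=0}^{T_m-1}\varphi_k(\sigma^tw)+O(1/P_k).
$$
Since $\varphi_k$ is continuous and $X$ is uniquely ergodic, the first term
tends to $\int\varphi_k\,d\mu$ as $m\to\infty$, uniformly in $w$. Using
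Proposition \ref{named} at level $m$ and letting $m\to\infty$ we obtain, for
{\em every} $p\in\TT^2$,
$$
\limsup_{N\to\infty}\frac1N\sum_{t=0}^{N-1}\varphi(f^t(p))\leq
\int\varphi_k\,d\mu+O(1/P_k).
$$
By Proposition \ref{isomorphism} and dominated convergence, the right-hand side
tends to $\int\varphi\circ\Theta\,d\mu$ as $k\to\infty$. The same argument
applies to $-\varphi$. So all the Birkhoff averages of $\varphi$ converge to its
integral with respect to $\Theta_*\mu$.
\epf

\section{Applications}

\noindent
We can now prove the realization theorems. By an {\em ergodic system} we mean an
invertible ergodic measure preserving transformation of a nonatomic Lebesgue
probability space. We use the Jewett-Krieger theorem in the following form
(\cite{j}, \cite{kr}; see also \cite{dgs}): every ergodic system is isomorphic
to a strictly ergodic homeomorphism of a Cantor set, which can be taken to be a
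subshift over a finite alphabet when the entropy is finite.

\begin{thm}
\label{thA}
An ergodic system is isomorphic to a minimal, uniquely ergodic $C^1$
diffeomorphism of $\TT^2$ if and only if its entropy is finite. The
diffeomorphism can be chosen to be a $C^1$ limit of smooth conjugates of a
minimal translation.
\end{thm}

\pf
A $C^1$ diffeomorphism of a compact manifold has finite entropy \cite{ku}.
Conversely, represent the system by a strictly ergodic subshift $X$ and apply
the construction in Section \ref{sec-construction}. The result follows from
Propositions \ref{convergence}, \ref{minimal}, \ref{isomorphism} and
\ref{unique}.
\epf

To reach infinite entropy we strengthen the contraction $\kappa$ at each level,
at the price of differentiability.

\begin{thm}
\label{thB}
Every ergodic system is isomorphic to a minimal, uniquely ergodic homeomorphism
of $\TT^2$.
\end{thm}

\pf
Represent the system by a strictly ergodic homeomorphism $\sigma$ of a Cantor
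set $X$. Take clopen partitions $\mathcal{P}_k$ with mesh tending to zero.
Repeating terms we can assume that $\mathcal{P}_1$ and $\mathcal{P}_2$ are
trivial and that $\mathcal{P}_{k+2}$ has at most $A_k$ atoms. We repeat Section
\ref{sec-construction} with two changes. The name $\nu_k(w)$ must now determine
the atoms of $\mathcal{P}_k$ containing $w,\dots,\sigma^{T_k-1}w$, and in
passing from level $k$ to level $k+1$ we use $\kappa=2^{-A_k^2}$.

The bound $\log(1/\lambda_{k+1})\leq T_{k+1}^2$ in Step 5 remains valid, and
each interval of level $k+1$ now contains at least
$\kappa^{-n/3}\geq2^{A_kT_{k+1}/9}$ letters. So, in Step 1 for level $k+2$, the
selection of the letters stores at least $A_kT_{k+2}/27$ bits. This suffices to
encode the whole $\mathcal{P}_{k+2}$-itinerary of length $T_{k+2}$. The cost of
$G$ is now $O(A_k^2)$. Hence $\Phi_k$ is still supported in $\Omega_k$, and
$\Phi_k$ and $f_{k+1}^{\pm1}$ have Lipschitz constants at most $\exp(A_k^3)$ for
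$k$ large.

Let us prove that $f_k$ and $f_k^{-1}$ converge uniformly. At level $1$ we do
not choose the first time of a wait as an idle time. Then both $H_1R^\tau$ and
$H_1R^{\tau-1}$ are affine on $Q_1$ for $\tau$ idle. Suppose that the same holds
at level $k$, and let $\delta_k$ bound the diameters of the two images of $Q_k$,
lifted to the plane. Consider one of the sets $H_{k+1}R^tZ$ forming
$\Omega_{k+1}$, where $Z$ is the core or a column. By Step 5 we have $t=s+\tau$
with $\tau$ idle at level $k$. Moreover, $g_{t-1}=g_t$ sends $Z$ affinely into a
cell $c$ with $R^sc\subset Q_k$. The sides of $R^sc$ are less than half those of
$Q_k$. Therefore $H_{k+1}R^t$ and $H_{k+1}R^{t-1}$ are affine on $Z$, with
images of diameter at most $\delta_k/2$.

By induction, the sets forming $\Omega_k$ and their preimages under $f_k$ have
diameters at most $2^{1-k}\delta_1$ for $k\geq2$. A point moved by $\Phi_k$
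stays in one of these sets. So the uniform distances from $f_{k+1}$ to $f_k$ and
from $f_{k+1}^{-1}$ to $f_k^{-1}$ are summable, and the limit $f$ is a
homeomorphism.

Everything after Proposition \ref{convergence} in Section \ref{sec-properties}
now applies. In the proof of Proposition \ref{isomorphism}, injectivity follows
because $w$ and $w'$ lie in the same atom of $\mathcal{P}_k$ for all large $k$.
\epf

The next consequence answers the question in \cite{bcl} about the regularity of
strictly ergodic examples on $\TT^2$.

\begin{clly}
\label{bernoulli}
For every $0<h<\infty$ there is a minimal, uniquely ergodic $C^1$ diffeomorphism
of $\TT^2$ with topological entropy $h$ whose invariant measure is Bernoulli. It
is topologically mixing. Its invariant measure is expansive, has nonzero
Lyapunov exponents and vanishes on every stable class.
\end{clly}

\pf
Apply Theorem \ref{thA} to a Bernoulli shift of entropy $h$. The variational
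principle gives the topological entropy. The measure is mixing and has full
support, so the map is topologically mixing. Ruelle's inequality \cite{ru},
applied to $f$ and $f^{-1}$, gives one exponent at least $h$ and another at most
$-h$. Finally, by Theorems 4.1 and 4.4 in \cite{am}, an ergodic measure with
positive entropy of a continuous map on a compact metric space is expansive and
gives measure zero to the stable classes.
\epf

\begin{rk}
For these maps $h$ is the only entropy of an invariant measure. So Katok's
intermediate entropy property fails for $C^1$ diffeomorphisms of $\TT^2$. Smooth
counterexamples in dimension at least three were given in \cite{lin}, while
\cite{k} and its refinements exclude $C^{1+\alpha}$ ones on surfaces.
\end{rk}

\begin{rk}
We do not claim that the invariant measure in Theorem \ref{thA} is absolutely
continuous. Our proof of unique ergodicity uses the dissipation of $G$, and it
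leaves open the realization problem for area preserving $C^1$ diffeomorphisms.
\end{rk}

\end{document}
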